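# Quasisymmetric suspensions of homology spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every PL homology $n$-sphere $H$, $n\ge3$, the polyhedron $\Sigma^2H$ is quasisymmetrically equivalent to the round $(n+2)$-sphere. This answers a question of Siebenmann and Sullivan. The equivalence can be chosen to have a Lipschitz inverse and any Hölder exponent below $1/n$. When $H$ is not simply connected, this range of exponents is exact.

## Introduction

A compact polyhedron carries a metric, well defined up to bi-Lipschitz equivalence. The Double Suspension Theorem therefore leads to the following.

**Distortion Question.** *How closely can a homeomorphism $\Sigma^2H^n\to S^{n+2}$ respect distances?*

Edwards [E] showed that such a homeomorphism exists when $H$ bounds a contractible manifold, and Cannon [C] settled the general case. Their shrinking arguments give no metric estimate. Siebenmann and Sullivan [SS] observed that if $\pi_1H\ne1$, the image of the suspension circle has Hausdorff dimension at least $n$. The homeomorphism then cannot have Hölder exponent above $1/n$. They asked whether it can be *quasisymmetric*, meaning that
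$$d(x,y)\le t\,d(x,z)\ \Longrightarrow\ |Fx-Fy|\le\omega(t)\,|Fx-Fz|$$
for some homeomorphism $\omega$ of $[0,\infty)$.

Heinonen and Semmes devote Questions 12–14 of [HS] to this sphere; see the recent survey [DPT]. We know of no earlier construction with even a Hölder estimate. For spaces built from the Bing double or the Whitehead continuum, the analogous question has a negative answer [Se, HW, PW].

**Quasisymmetric Suspension Theorem.** *Let $H$ be a closed PL $n$-manifold with the integral homology of $S^n$, $n\ge3$, and let $0<\alpha<1/n$. There are a quasisymmetric homeomorphism $F:\Sigma^2H\to S^{n+2}$ and a constant $K$ such that*
$$K^{-1}d(x,y)\le|Fx-Fy|\le K\,d(x,y)^\alpha .$$
*If $\pi_1H\neq1$, no quasisymmetric homeomorphism satisfies the upper bound with $\alpha=1/n$.*

We do not treat higher suspensions, nor the exponent $1/n$ for maps that are not quasisymmetric.

The paper is arranged as follows.

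**Prologue:** *Consequences, preliminaries and notation.*

**Part I:** *A strand of bounded shape can be spread over a handle.* This is the main construction, and it replaces Bing shrinking. It is related to the reverse plus construction of Hausmann and Vogel [HV], and it uses commutators in the spirit of Štan'ko and Cannon.

**Part II:** *Every bounded chain contains a finer chain of universal shape.* Engulfing reduces this to Part I, and Nash's twisting [N] removes the inherited distortion.

**Part III:** *The double suspension is a quasisymmetric sphere.* Here Part II is iterated.

**Part IV:** *The exponent $1/n$ cannot be reached.*

## Prologue: Consequences, preliminaries and notation

### 1. Consequences

The group $O(2)$ acts isometrically on the join $\Sigma^2H=H*S^1$. Conjugating by $F$ gives the following.

**Corollary.** *Suppose $\pi_1H\ne1$. There is a uniformly quasiconformal action of $O(2)$ on $S^{n+2}$ which is transitive on a wild quasicircle with complement $H\times\mathbb R^2$. Its reflections are quasiconformal involutions whose fixed set is the non-manifold $\Sigma H$.*

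### 2. Preliminaries

Put $N=n+2\ge5$. We use the topological Poincaré, annulus and $s$-cobordism theorems, Stallings engulfing, and the following results. A family of embeddings is *precompact* if it lies in a compact set of embeddings.

**(D) Deformation** [EK, Su, TV]. Let $O$ be open in an $N$-manifold, let $A\subset O$ be compact, and let $A'$ be closed. Let $u$ be an embedding of $O$ that is close enough to the inclusion and equals it on a fixed neighborhood of $A'$. Then $u$ agrees on $A$ with an ambient homeomorphism near the identity. This homeomorphism fixes $A'$, has support in a fixed compact subset of $O$, and depends continuously on $u$. In $\mathbb R^N$, with $A'=\emptyset$, it can be taken locally bi-Lipschitz if $u$ is. Also, embeddings between PL $N$-manifolds can be approximated by locally bi-Lipschitz ones.

A finite covering argument gives this consequence.

**(F)** Suppose a precompact family of embeddings $O\to\mathbb R^N$ has finitely many restrictions to a neighborhood of $A'$. After precomposition with homeomorphisms as in (D), drawn from a precompact family, each member agrees on $A$ with one of finitely many members.

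**(KS) Smoothing** [KS]. Let $A$ be closed in an $N$-manifold $W$, and suppose $H^i(W,A)=0$ for $i\ge3$ with all coefficients. Then a smooth structure given near $A$ extends to $W$, and any two extensions are concordant rel $A$. On any $N$-manifold, structures concordant rel $A$ differ by an isotopy rel $A$ that is smaller than any given positive function.

**(CF) Approximation** [CF, in its local form]. A map is a *$\beta$-equivalence* over a set if it has a homotopy inverse there, with the tracks of both homotopies of diameter $<\beta$ in the target. For each $\delta>0$ there is $\beta>0$ with the following property. Let $Q\subset\mathbb R^N$ be a cube of side $\ell$, and let $q:Y^N\to\mathbb R^N$ be a proper $\beta\ell$-equivalence over $4Q$. Then there is an embedding $g_Q:3Q\to Y$ with
$$|qg_Q-\mathrm{id}|<\delta\ell,\qquad g_Q(3Q)\supset q^{-1}(\tfrac52Q).\tag{0}$$

**(H) Eventual Hurewicz** [Q, §5]. Let $q:Y^N\to\mathbb R^N$ be a proper surjection. Suppose that for each $r$ there is $r'$ such that the preimage of every $r$-ball maps trivially, on $\pi_1$ and on reduced homology, to the preimage of the concentric $r'$-ball. Then $q$ is a $K$-equivalence, where $K$ depends only on $N$ and finitely many values of $r\mapsto r'$. This also holds locally.

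The next lemma is the coloring method of Tukia and Väisälä [TV].

**Gluing Lemma.** *For each $\epsilon>0$ there is $\delta>0$ with the following property. Take dyadic cubes with disjoint interiors, whose sides differ by a factor at most $4$ whenever $4Q$ meets $4Q'$. Given a map $q:Y^N\to\mathbb R^N$ and embeddings $g_Q$ satisfying (0), there is an embedding $g$ of the union of the cubes in $Y$ with $|g_Q^{-1}g-\mathrm{id}|<\epsilon\,\mathrm{side}(Q)$ on each $Q$.*

*Up to homothety, $g_Q^{-1}g|Q$ is determined by the cubes within boundedly many steps of $Q$ and their transition maps $g_{Q'}^{-1}g_{Q''}$. It is the identity if these maps are, and it is locally bi-Lipschitz if they are.*

*Proof.* Color the cubes with boundedly many colors, so that the cubes $4Q$ of one color are disjoint. Inductively define $g$ on the union of the cubes $(1+2^{-i})Q$ of color at most $i$.

For $Q$ of color $i$, the map $g_Q^{-1}g$ is close to the inclusion where it is already defined in $2Q$. By (D), it agrees with a small homeomorphism $\hat u$ on the part of $\frac74Q$ covered by the cubes $(1+2^{-i})Q'$ of earlier colors. Extend $g$ by $g_Q\hat u$. Points with the same image are close together, so they lie in a common domain of injectivity.

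Only finitely many configurations of cubes occur, so one $\delta$ suffices. Always make the same choice for the same data, and take $\hat u=\mathrm{id}$ when possible. ∎

### 3. Definitions and notation

Let $G=\pi_1H$, a perfect group. By Freedman and Kervaire [Fr, Ke], $H$ bounds a compact contractible topological manifold $C$. Removing collars gives smaller copies $C_0\subset C_1\subset C$. Fix a homeomorphism $\sigma:C\to C_0$ that moves $\partial C$ along the collar lines.

Put $B=C_1\times[0,1]$, $B_0=C_0\times[0,1]$ and $S=\partial B\approx S^{N-1}$. The closure $S_Z$ of $S-B_0$ is a copy of $H\times I$.

A *chain* is an embedding $f:C\times\mathbb R/L\mathbb Z\to\mathbb R^N$, where $L>10$ is an integer. The second coordinate is *time*. The $j$-th *block* is $f|C\times[j,j+1]$, and its diameter is $|f|_j$. A *window* is a restriction to an integer time interval of length ten. A family of chains is *bounded* if its windows are precompact modulo homotheties and time translations.

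On $\mathbb R^n$, $|x|$ is the maximum norm. The letter $K$ denotes constants that may change from line to line.

## Part I. A strand of bounded shape can be spread over a handle

A *strand* is an embedding $c:C_0\times[0,m]\to B$, with $m$ an integer, of the form $c(y,t)=u(y,t/m)$, where $u$ is a homeomorphism of $B$ fixing $\partial B$. Its windows are defined as for chains.

A *handle* is an embedding $h:[-4,4]^n\times D^2\to B$ that meets $\partial B$ exactly in the image of $[-4,4]^n\times\partial D^2$, which lies in $\partial C_1\times(0,1)$. Its coordinates are $(x,v)$, its *sheet* is $\{v=0\}$, and its *loop* is $0\times\partial D^2$.

**Handle Proposition.** *There are finitely many handles whose loops normally generate $G$, and for each of them there are strands $c_k$, for infinitely many $k$, with the following properties. The constant $K$ and the lists do not depend on $k$.*

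1. *At most $K$ windows fail to lie in $\{|x|\le\frac72\}$. These* exceptional *windows include the first and the last, miss $\{|x|\le3\}$, and belong to a finite list.*
2. *In handle coordinates, every other window is a member of a finite list followed by a homothety of ratio $2^{-i}$, $i\le k$. It lies in $\{|v|\le\min(\frac12,K2^{-i})\}$.*
3. *At most $K2^{i(n-1)}$ windows have a given $i<k$. The number with $i=k$ lies between $2^{kn}/K$ and $K2^{kn}$, and these include all windows meeting $\{|x|\le2\}$.*

The idea is to give the pair $(B,B_0)$ a new geometry in which $B_0$ has bounded shape, and then to recognize this geometry as Euclidean.

### Step 1. The fiber

**Lemma 1.** *There are finitely many embeddings $E\times D^{n-2}\subset H\times(0,1)$ with these properties. Each $E$ is the exterior of a knot with Alexander polynomial $1$ in a homology $3$-sphere. The map $\pi_1E\to G$ is onto and kills the meridian. The longitudes normally generate $G$.*

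*Proof.* First choose a homology $3$-sphere whose group maps onto $G$. For $n=3$, take $H$. In general, map $\pi_1(\#_rS^1\times S^2)$ onto $G$. Since $G$ is perfect, the kernel contains a link representing a basis of $H_1$. Integer surgery on this link gives the required sphere.

Represent generators of its group by knots. Crossing changes between and within the bands of a Seifert surface add arbitrary symmetric matrices to the Seifert matrix. So we can make each Alexander polynomial trivial without changing the homotopy class.

For $n=3$, the embedding is evident. For $n\ge4$, the parallelizable manifold $E\times D^{n-2}$ has handles of index at most $2$. It embeds in the spin manifold $H\times(0,1)$ by general position, with the $1$-handles framed so that the induced spin structure extends. ∎

Fix one $E$, placed in $\partial C_1\times(0,1)\subset S_Z$. Its infinite cyclic cover $\tilde E$ is acyclic. Let $\tau$ be the deck translation. Let $\theta:\tilde E\to\mathbb R$ lift a PL map $E\to\mathbb R/\mathbb Z$ which is the meridional coordinate near $\partial E$. Base $\pi=\pi_1\tilde E$ along a line covering a meridian. Then $\pi$ is perfect, and $\varphi:\pi\to G$ is onto with $\varphi\tau=\varphi$.

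**Lemma 2.** *There are finitely many $a_i\in\pi$ whose $\tau$-translates generate $\pi$, and which satisfy relations*
$$a_i=w_i(a)\,\nu_i .$$
*Here $w_i$ is a word in the $a$'s with all exponent sums zero. The element $\nu_i$ is a product of commutators $[\xi,\xi']$, where $\xi,\xi'$ are products of conjugates of elements $\tau^lb(a)$, with each $b$ a word trivial in $G$.*

*Proof.* Let $\mathcal N=\ker\varphi$. Choose a finite set whose translates generate $\pi$. Arrange that it contains lifts of generators of $G$ together with their images under $\tau$. The group $\pi/[\mathcal N,\mathcal N]$ is perfect, so the image of this set lies in $J'=[J,J]$ for some finitely generated subgroup $J$.

The kernel $A$ of $J\to G$ is a finitely generated $\mathbb ZG$-module, because $G$ is finitely presented. The augmentation ideal $I$ satisfies $I^2=I$. From $J=J'A$ we get $J'=[J',J']\cdot IA$. Moreover $IA=[J',IA]\subset[J',J']$. Hence $J'$ is perfect. It is finitely generated, because $IA$ is a finitely generated module and $J'/IA$ is an extension of $G$ by a subgroup of $A/IA$.

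Let the $a_i$ consist of our finite set and lifts of generators of $J'$. Then $a_i=w_i(a)\nu_i$ with $\nu_i\in[\mathcal N,\mathcal N]$.

Finally, kill all the elements $\tau^lb(a)$. Each subgroup $\tau^l\langle a\rangle$ becomes a copy of $G$, and consecutive copies coincide. So these elements normally generate $\mathcal N$. ∎

### Step 2. The sheet

Glue two copies of $[-5,5]^n$, the *front* and the *back*, along their boundaries. Choose integers $R_1$ and $k_0<k$ with $4R_12^{-k_0}\le1$.

Tile the back, and the part $|x|\ge3$ of the front, by cubes of side $2^{-k_0}$. Continue inward on the front with $R_1$ concentric layers of side $2^{-i}$, for each $i=k_0,\dots,k-1$. Fill the rest, which contains $|x|\le\frac52$, with cubes of side $2^{-k}$. Write $\lambda(x)$ for the local side length.

Delete $\{|x|<2^{-k_0}\}$ from the back, leaving a disc $\Delta$. The *height* $\Delta\to[0,T]$ vanishes on $\partial\Delta$ and increases linearly by one across each layer. It equals $T$ on the *tip*, the cube $|x|\le2^{-k}$ of the front. The *slit* is a strip, about one cube wide, along the positive $x_1$-axes of the two faces. It meets each level sphere in an $(n-1)$-ball.

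Until Step 6, distances are counted in cubes. A construction over $\Delta$ has *finite type* if it uses boundedly many pieces near each cube, of finitely many kinds, with finitely many gluing maps. These bounds and lists must not depend on $k$, $k_0$ or $R_1$.

Choices of bounded range, such as putting discs in general position, preserve finite type. Indeed, color the locations so that those of one color are far apart. Treat one color at a time, and always make the same choice in the same surroundings. All choices below are made this way.

### Step 3. A local homology equivalence

Attach a collar $S\times[0,T]$ to $B$ along $S\times T$. Prolong $B_0$ through it as a product, and call the result the *core*. Embed $\tilde E$ in $S_Z\times\mathbb R$ as the graph of $\theta$ over $E$. Its normal bundle is trivial of rank $n-1$. Its boundary is an annulus that meets each $S\times t$ in a longitude.

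Remove from the collar a level-preserving tubular neighborhood $S^1\times\operatorname{int}D^n\times[0,T]$ of this annulus, and call the result $Y_0$. We have only pushed in part of the boundary, so $(Y_0,\text{core})\approx(B,B_0)$. The closure $Z$ of the complement of the core is a PL spin manifold with fundamental group $G$.

The newly exposed boundary, the *belt*, is
$$S^1\times\big(S^{n-1}\times[0,T]\cup D^n\big).$$
What remains of $\tilde E$ has a tubular neighborhood $\tilde E\times D^{n-1}$. It meets the belt over $D^{n-1}\times[0,T]$, for a ball $D^{n-1}\subset S^{n-1}$. Identify the belt with $S^1\times\Delta$, preserving height, so that the complementary strip is the slit, with a parametrization of finite type.

Extend the projection of the belt to a map $q:Y_0\to\Delta$ as follows. On $\tilde E\times D^{n-1}$, put $q(y,v)=(v,\theta(y))$. Send the rest of the collar periodically into the slit, and send $B$ into the tip. The first and last few levels have bounded size, and there any fixed extension will do.

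Off the slit, $Y_0$ is the fiber product of $\theta$ and the height. Over the slit it is periodic. So it has finite type. A *fiber loop* at height $j$ is a copy of $\tau^ja_i$ in some $\tilde E\times v$.

**Lemma 3.** *For each $r$ there is $r'$ such that the following holds when $R_1\ge r'$. Let $U\subset U'$ be the $r$- and $r'$-neighborhoods of a cube of the front. Then $q^{-1}U\to q^{-1}U'$ is zero on reduced homology, and every loop in $q^{-1}U$ is a product of conjugates of fiber loops in $q^{-1}U'$.*

*Proof.* Near the tip, the inclusion factors through a shorter copy of $Y_0$, which is contractible. Elsewhere, $U$ lies in a bounded box of the form (ball in a level) $\times$ (height interval). We can enlarge the box so that it either misses the slit or surrounds it.

In the first case its preimage is a ball times a piece of $\tilde E$. The claims then follow from acyclicity, periodicity and Lemma 2.

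In the second case its preimage is a piece of the periodic manifold obtained from $(S-\text{longitude neighborhood})\times\mathbb R$ by removing a thin neighborhood of $\tilde E$. It suffices to show that this manifold is contractible.

Before the removal it is simply connected. Its reduced homology is generated by an $(n-1)$-sphere of the belt that meets $\tilde E$ once. Since $\tilde E$ is acyclic, the exact sequence of the pair shows that the complement is acyclic. The removal can affect $\pi_1$ only when $n=3$. In that case the meridian of $\tilde E$ bounds a disc in the belt, across the slit. ∎

The last argument also shows that the part of $Z$ in this periodic manifold has fundamental group $G$.

### Step 4. Fingers

Choose $c$ so that the loops, translations and homotopies of Lemma 2 involve only heights within $c$ of zero.

At each integer height $j\in[c,T-c]$, choose periodically a *root*. This is a small copy of $(B,B_0)$ about a piece of the core in the collar. For $j\in[2c,T-2c]$, choose also an edge path in level $j$ which starts at the slit and goes around a spanning tree. The roots and the steps of these paths are called *sites*. Each nonroot site $z$ has a predecessor $z^-$ at the same height.

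Lift the paths to disjoint arcs in $\operatorname{int}Z$ that start on the roots. Add arcs joining each nonroot site to a nearby site at each height within $c$ of its own. All these arcs run parallel to the section $\mathrm{pt}\times\Delta$ of the belt, apart from a periodic connection from each root to that section. The section is simply connected and the meridian of $E$ is trivial in $G$. Hence the arcs identify the groups at the various sites with $G$ consistently.

Let $Y_{\rm in}$ be the union of the roots and thin tubes about all these arcs. Let $Y_{\rm out}$ be the closure of its complement.

Now pull the core along each of the paths. Precisely, a root together with the tube of its path, of length $\ell$, can be identified with
$$(S\times[0,\ell]\cup B)-(\text{neighborhood of }\mathrm{pt}\times[0,\ell]),\qquad \mathrm{pt}\in S_Z .$$
The cross-section here is $S$ minus a disc, which is a ball. Replace the core of the root by the prolonged core of this model, which runs out along the tube and back. This changes the core by a homeomorphism supported in $Y_{\rm in}$.

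At every site, $Z\cap Y_{\rm in}$ now contains a punctured copy of $S_Z$, with group $G$. Parametrize the core by $C_0\times[0,m]$, using one unit of time for each step along a collar or tube.

### Step 5. Surgery

We attach abstract handles to a collar on $\partial Y_{\rm in}$, away from the core.

For each nonroot site $z$ and each $i$, attach a $1$-handle $\alpha_{z,i}$ near $z$. At a root, let $\alpha_{z,i}$ instead denote a loop in $Z\cap\partial Y_{\rm in}$ representing $\varphi(a_i)$. For each nonroot $z$ at height $j$, attach $2$-handles along the words
$$\alpha_{z,i}^{-1}\;w_i(\alpha_{z^-})\;\nu_i(\alpha).\tag{1}$$
In $\nu_i$, the letter $\tau^la_h$ is read as $\alpha_{z',h}$, where $z'$ is the site at height $j+l$ joined to $z$. For $l=0$ we take $z'=z$.

These handles embed in $Z$ on both sides of $\partial Y_{\rm in}$.

* **Outside**, send $\alpha_{z,i}$ along the fiber loop $\tau^ja_i$ near $z$. The root loops are homotopic nearby to the corresponding fiber loops, by the remark after Lemma 3. So (1) has a bounded null-homotopy, by Lemma 2.
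* **Inside**, send $\alpha_{z,i}$ along a loop representing $\varphi(a_i)$ in the copy of $S_Z$ at $z$. Each word $b$ in $\nu_i$ lies at a single site and dies there. Also $\varphi(a_i)=w_i(\varphi a)$. So (1) again has a bounded null-homotopy.

Since $N\ge5$, general position makes the discs embedded and disjoint. Frame the $1$-handles so that both sides induce the same spin structure. The two discs then induce the same framing on each attaching circle.

The two copies of each $1$-handle form a thickened circle in $Z$. After surgery on these circles, the two copies of each $2$-handle form a thickened $2$-sphere. Do surgery on these spheres too, and call the result $Y_1$. Extend $q$ over the new pieces, with finite type.

**Lemma 4.**

(a) *$Y_1$ is homeomorphic to $Y_0$ by a map fixing the boundary and the core.*

(b) *Lemma 3 holds for $Y_1$, with the stronger conclusion that all loops in $q^{-1}U$ die in $q^{-1}U'$.*

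*Proof.* (a) The trace of the surgeries on $Z$ has handles of index $2$ and $3$, and is a product over $\partial Z$. The attaching circles are trivial in $G$, and the dual handles have index at least $3$. So both ends and the trace have fundamental group $G$.

The incidence matrix over $\mathbb ZG$ consists of the Fox derivatives of the words (1). A commutator of two words trivial in $G$ contributes zero. Thus the $3$-handle $(z,i)$ is incident only to its own $2$-handle, with coefficient in $\pm G$, and to the $2$-handles at $z^-$. Order the sites along their paths. The matrix is then triangular with trivial units on the diagonal. The trace is an $s$-cobordism of dimension $N+1\ge6$, hence a product.

(b) Over $\mathbb Z$ the same matrix is minus the identity, since the exponent sums of $w_i$ and $\nu_i$ vanish. So, seen from either end, the handles cancel homologically in pairs of bounded size. Cycles and the chains they bound can therefore be transferred between $Y_0$ and $Y_1$ with bounded displacement. This proves the homological statement.

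A local loop in $Y_1$ is homotopic in the trace to a loop in $Y_0$, and then to a product of conjugates of fiber loops. Every vertex at height $j$ is near a site at that height. So each fiber loop can be moved across a nearby $2$-handle into the cross-section of a tube, or into a root, and there it dies. Fiber loops near the tip die already in $Y_0$. Finally, push the null-homotopy into $Y_1$. This is possible because the dual handles have index at least $3$ and bounded size. ∎

### Step 6. Straightening

Form $Y$ by attaching a collar $S^1\times\Delta\times[0,1]$ to the belt of $Y_1$. Extend $q$ to a map $Y\to\Delta\times D^2$ by polar coordinates. It sends $Y_1$ to $\Delta\times0$ and is a homeomorphism elsewhere.

By Lemma 4(b) and (H), $q$ is locally a $K\lambda(x)$-equivalence over the front. Here $K$ is independent of $k,k_0,R_1$, once $R_1$ is large. Choose a power of two $R\gg K$, then $R_1=32R$, and then $k_0$ so large that $R2^{-k_0}$ is very small. These numbers are now fixed.

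Tile $[-\frac92,\frac92]^n\times[-\frac12,\frac12]^2$ by dyadic cubes $Q$ of side $R\lambda(x)$. If $4Q$ misses the sheet, take $g_Q=q^{-1}$. Otherwise choose $g_Q$ by (CF), once for each of the finitely many local types.

The Gluing Lemma gives an embedding of finite type. It equals $q^{-1}$ beyond a bounded multiple of $\lambda(x)$ from the sheet, so it yields an embedding
$$g_k:[-4,4]^n\times D^2\to Y.$$
Windows of the core occupy boundedly many pieces of $Y$. Read through $g_k^{-1}$, they therefore satisfy (2) of the Proposition. The number of windows at each height is comparable to the number of cubes there, which gives (3).

The closure of $Y-\operatorname{im}g_k$ and its attaching map have only finitely many possibilities. Pass to infinitely many $k$ for which they agree, and fix one such value $k_*$. Identify the corresponding pair $(Y,\text{core})$ with $(B,B_0)$, and put $h=g_{k_*}$. The loop of $h$ is the longitude of $E$.

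For any other $k$, map $Y$ to $B$ by $hg_k^{-1}$ on the handle and by the identity elsewhere. On the boundary, this map agrees with a homeomorphism of pairs $(Y,\text{core})\to(B,B_0)$ supplied by Steps 3 and 4 and Lemma 4(a). Indeed, the only ambiguity is a homeomorphism of the disc $\Delta$ rel boundary, and the Alexander isotopy removes it. So the image of the core is a strand $c_k$.

Its exceptional windows lie over a fixed finite set of cubes, which gives (1). This proves the Handle Proposition. ∎

## Part II. Every bounded chain contains a finer chain of universal shape

**Refinement Proposition.** *There is a bounded family $\mathcal B$, depending only on $H$, with the following property. Let $\mathcal F$ be any bounded family, let $s>n$, and let $\eta>0$ be small enough. Then there is an integer $M\ge10$ such that each $f\in\mathcal F$ admits a homeomorphism $\Psi:C\times\mathbb R/ML\mathbb Z\to C\times\mathbb R/L\mathbb Z$ satisfying these conditions.*

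1. *$\Psi(y,t)=(y,t/M)$ on the boundary, and the time coordinate of $\Psi(y,t)$ is always within $2$ of $t/M$. The restrictions to the sets $C\times[jM,(j+1)M]$ are precompact modulo time translations.*
2. *The chain $f'=f\Psi(\sigma\times\mathrm{id})$ belongs to $\mathcal B$.*
3. *The ratios $r_l=|f'|_l/|f|_j$, for $jM\le l<(j+1)M$, satisfy $\sum r_l^s\le\frac12$ and $\sum r_l\ge2$. The first and the last lie in $[\eta^2,\eta^{2/3}]$.*

The point is that $\mathcal B$ does not depend on $\mathcal F$. Three lemmas precede the proof.

Divide $C_1\times\mathbb R/\mathbb Z$ into consecutive copies of $B$, one for each handle $h_i$ of Part I. Let $\mathcal K$ be what remains after deleting the sets $h_i(\{|x|<1\})$. Fix concentric coordinate balls $D\subset2D\subset3D$ in $\operatorname{int}C$, and put $W=\operatorname{int}C\times\mathbb R/\mathbb Z$.

**Engulfing Lemma.** *There is a compactly supported homeomorphism $\gamma$ of $W$, isotopic to the identity, with $\gamma\mathcal K\subset\operatorname{int}D\times\mathbb R/\mathbb Z$. Moreover, $W$ has a smooth structure which is standard on $\operatorname{int}3D\times\mathbb R/\mathbb Z$ and makes each $\gamma h_i$ smooth near $\{|x|\le\frac72,\ |v|\le\frac34\}$.*

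*Proof.* By (KS), choose a smooth structure that makes the $h_i$ smooth near these sets, and triangulate it.

The set $W-\mathcal K$ is the outer collar with open $2$-handles attached along loops that normally generate $G$. Its fundamental group is therefore $\mathbb Z$. Since $W\simeq S^1$, the pair $(W,W-\mathcal K)$ is $2$-connected.

Stallings engulfing moves $\mathcal K$ off the $2$-skeleton, and hence close to a finite part of the dual $(N-3)$-skeleton. This complex can be engulfed by $\operatorname{int}D\times\mathbb R/\mathbb Z$, whose inclusion in $W$ is a homotopy equivalence.

Transport the smooth structure by the resulting $\gamma$. By (KS), a small further isotopy makes it standard on the larger tube. ∎

Lift these data periodically. Choose $b$ so that each $\gamma h_i$, and the $\gamma$-image of each window of the concatenated strands, has time extent less than $b$.

**Tube Lemma.** *Let $\eta$ be small and let $P$ be a large integer. Each $f\in\mathcal F$ has a reparametrization $f_1=f\Psi_1$, where $\Psi_1$ satisfies condition (1) with $P$ for $M$ and $\frac32$ for $2$, such that the following hold.*

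* *Near $D\times\text{time}$, $f_1$ is smooth, with finitely many restrictions to integer intervals of a given length, modulo homothety and time translation.*
* *On $D\times[l-b,l+b]$, it is $\delta_l$ times a $K$-bi-Lipschitz map, where $K=K(b,N)$.*
* *$\delta_{jP}$ is comparable to $\eta|f|_j$, and $\sum_{l=jP}^{(j+1)P}\delta_l^s\le K_{\mathcal F}(\eta|f|_j)^s$.*

*Proof.* Let $\rho_j$ be the power of two in $(\frac12\eta|f|_j,\eta|f|_j]$. Choose a point of $\rho_j\mathbb Z^N$ nearest to $f(0,j)$. Center there an axis-parallel cylinder of radius and length $2\rho_j$. For small $\eta$, it lies well inside $f(D\times[j-\frac18,j+\frac18])$.

By (F) and the annulus theorem, alter $f$ near time $j$ so that it maps a fixed short piece of $2D\times\text{time}$ affinely onto this cylinder. Consecutive cylinders have finitely many relative positions. By (F) and (KS), alter $f$ between them so that it is smooth near $2D\times\text{time}$, with finitely many pieces up to homothety.

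Parametrize the central curve by arclength $u$. Choose a smooth width $w(u)$ with $|w'|\le1$. It equals $\rho_j/4$ at the center of each cylinder, falls off linearly inside the cylinder apart from rounded corners, and is a very small constant in between. Choose each constant so that $\int du/w=P$ from one center to the next. These constants tend to zero as $P$ grows.

Use the time $t=\int du/w$ and an orthonormal normal frame homotopic to the given one. The tube of width $w$ then has the asserted distortion, with $\delta_l$ the value of $w$ at time $l$. The tapers contribute a geometric series to $\sum\delta_l^s$, and the thin part contributes $O(P^{1-s})|f|_j^s$. Uniqueness of tubular neighborhoods supplies $\Psi_1$. ∎

The *distortion* of an injective linear map is the ratio of its largest singular value to its smallest.

**Twisting Lemma.** *Let $e$ be a smooth embedding in $\mathbb R^N$ of a neighborhood of $[-2,2]^n\times0$. Suppose $De(x,0)$ has distortion at most $K$ for $|x|\ge1$. After precomposition with a diffeomorphism supported near the sheet in $\{|x|<\frac32\}$, the derivative has distortion at most $K'(K,N)$ along the whole sheet.*

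*Proof.* Let $g_0$ be the metric induced on the sheet. For large $a$, write
$$a\,dx^2-g_0=\sum_i b_i^2\,d\psi_i^2,$$
a finite sum with smooth coefficients. Let $\chi$ be a cutoff equal to $1$ on $|x|\le1$ and supported in $|x|<\frac54$.

Add successively Nash's normal perturbations
$$\mu^{-1}\chi b_i\,\big(\cos(\mu\psi_i)\,\mathbf n_1+\sin(\mu\psi_i)\,\mathbf n_2\big),$$
where $\mathbf n_1,\mathbf n_2$ is the current orthonormal normal frame and $\mu$ is large. Each is a small normal section, so it is realized by an ambient isotopy. Each adds $\chi^2b_i^2d\psi_i^2+O(1/\mu)$ to the metric. The final metric is close to $(1-\chi^2)g_0+\chi^2a\,dx^2$, which has bounded distortion.

Now use uniqueness of tubular neighborhoods to make the two normal derivatives orthogonal to the sheet and to each other, and of length comparable to the tangential ones. Over $\frac54\le|x|\le\frac32$, Gram–Schmidt interpolation returns to the old derivative with bounded distortion. ∎

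*Proof of the Refinement Proposition.* Pass to $f_1$, and consider the embeddings $f_1\gamma h_i$, one for each handle and each period. Modulo homothety they form a precompact family. They have finitely many restrictions to $\{|x|\ge1\}$, since this set goes into the tube.

Each of them can be smoothed by a homeomorphism supported in $\{|x|\le1,\ |v|\le\frac34\}$. Indeed, the smooth structure pulled back by $f_1$ agrees with the periodic one near $D\times\text{time}$, which is a deformation retract. So the two are concordant rel this tube. Restrict the concordance to the open handle and apply (KS).

Use (F) to reduce to finitely many embeddings, smooth each one, and apply the Twisting Lemma. Its input constant depends only on the Tube Lemma and the fixed maps $\gamma h_i$. Together these changes define a homeomorphism $\Psi_2$ supported in the sets $\gamma h_i(\{|x|<\frac32\})$.

Choose a strand $c_k$ with large $k$ for each handle, and concatenate them periodically. Let $m$ be their total time length. By the definition of a strand, the concatenation extends to a periodic homeomorphism $\kappa$ defined on $C\times\text{time}$, with $\kappa(y,t)=(y,t/m)$ on the boundary. Put
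$$\Psi=\Psi_1\Psi_2\gamma\kappa,\qquad M=Pm.$$
Condition (1) holds for large $P$.

For (2), consider first a window that misses the sets $\{|x|\le\frac32\}$. It lies in $\mathcal K$ and is unaffected by $\Psi_2$. Either it comes from a fixed finite list, or it is a homothetic copy of a listed embedding followed by the fixed smooth map $\gamma h_i$. In both cases $f_1$ is then applied inside the tube, where it is uniformly bi-Lipschitz up to scale.

Any other window has ratio $2^{-k}$ and lies within $K2^{-k}$ of the sheet. For large $k$, each of the finitely many twisted embeddings is almost affine there, with distortion at most $K'$.

Thus every window of $f'$ is, up to scale, a member of a fixed finite list followed by a uniformly bi-Lipschitz map. Neither the list nor the constant depends on $\mathcal F$, $s$ or $\eta$. These conditions define $\mathcal B$.

For (3), consider period $l$. Its exceptional blocks and its blocks with $i<k$ contribute at most
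$$K\delta_l^s\Big(1+\sum_i2^{i(n-1-s)}\Big)\le K\delta_l^s$$
to the sum of $s$-th powers of diameters. Summed over the $P$ periods, this is at most $K_{\mathcal F}(\eta|f|_j)^s$.

The remaining blocks number about $2^{kn}$ and have diameter about $2^{-k}|f|_j$, with constants independent of $k$. As $k\to\infty$, their contribution to $\sum r_l^s$ tends to zero, and their contribution to $\sum r_l$ tends to infinity. The first and last ratios are comparable to $\eta$. Choosing $\eta$, then $P$, then $k$ gives (3). ∎

## Part III. The double suspension is a quasisymmetric sphere

Put $s=1/\alpha$. Up to bi-Lipschitz equivalence,
$$X=\Sigma^2H=(H\times D^2)\cup(cH\times S^1),$$
where $cH$ is the cone on $H$. Let $d(x)$ be the distance from $x$ to the suspension circle.

### Step 1. The limit map

The manifold $(H\times D^2)\cup(C\times S^1)$ is a homotopy sphere, hence $S^N=\mathbb R^N\cup\infty$. Choose the identification so that $\infty$ lies in the first piece and the map is bi-Lipschitz near that point. The second piece gives a chain, and one refinement gives a chain $f_0\in\mathcal B$.

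Now iterate the Refinement Proposition with $\mathcal F=\mathcal B$. We obtain homeomorphisms $\Psi_k$ and chains $f_{k+1}=f_k\Psi_k(\sigma\times\mathrm{id})$, all with the same $M$.

Map $H\times D^2$ onto the closed complement of $f_0$. On the part of $cH\times\mathbb R/L\mathbb Z$ with cone coordinate $\rho\in[M^{-k-1},M^{-k}]$, put
$$F_0(y,\rho,t)=f_k\Psi_k\big((y,\rho),M^{k+1}t\big).$$
Here $(y,\rho)$ is rescaled to a point of the collar between $\partial C_0$ and $\partial C$. The formulas agree where the layers meet.

Let $\delta_k(t)$ be the diameter of the block of $f_k$ containing time $M^kt$. Put
$$U_k(t)=f_k\big(C\times[M^kt-3,M^kt+3]\big).$$
By (1), the sets $U_k(t)$ are nested. By (3), their diameters tend to zero geometrically. Every point with time $t$ and $\rho\le M^{-k}$ maps into $U_k(t)$. For $t\ne t'$, the sets $U_k(t)$ and $U_k(t')$ are eventually disjoint. Hence $F_0$ extends to a homeomorphism $X\to S^N$. Let $\Lambda$ be the image of the circle.

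Near the circle, $F_0$ has two properties.

**(A)** Its restrictions to the balls $B(x,d(x)/2)$ are precompact, after rescaling source and target.

**(B)** For small $r\ge d(x)/2$, there is $\delta(x,r)$ such that
$$B\big(F_0x,\delta(x,r)/K\big)\subset F_0B(x,r)\subset B\big(F_0x,K\delta(x,r)\big).$$

Property (A) follows from the precompactness of the windows and of the $\Psi_k$. In (B), take $\delta=\delta_k(t)$ with $M^{-k}$ comparable to $r$. The right inclusion follows from the sets $U_k$.

For the left inclusion, use (A) if $r$ is comparable to $d(x)$. Otherwise $F_0x$ lies in $f_k\Psi_k(C_0\times\text{time})$. By precompactness, a ball of radius $\delta_k(t)/K$ about it lies in a window of $f_k$. The preimage of that window is within $KM^{-k}$ of $x$.

### Step 2. The exponent

Define a measure $\mu$ on the circle by giving each initial block mass one and dividing the mass of each block among its $M$ children. Give the first and last child the fraction $\eta^2$. Give each other child the fraction $r_l^e$, where $e\in[1,s]$ is chosen to make the total one. This is possible by (3).

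Every fraction lies between $r_l^s$ and $r_l$. So a block of diameter $\delta$ has mass between $\delta^s/K$ and $K\delta$.

The fractions are bounded below, and all end fractions are equal. Hence adjacent intervals of the same generation have comparable mass, and $\mu$ is doubling. The parametrization of the circle by $\mu$-length is therefore quasisymmetric. By the Beurling–Ahlfors theorem it extends to a quasisymmetric homeomorphism $\psi$ of the closed disc. We take $\psi$ to be the identity on a compact subdisc containing the disc coordinate of $F_0^{-1}(\infty)$.

Regard $X$ as $H\times\overline{D^2}$ with $H\times z$ collapsed for each boundary point $z$. Then $F_1=F_0\circ(\mathrm{id}\times\psi)$ still satisfies (A) and (B). Now $\delta(x,r)$ is comparable to the diameter of a block of mass about $r$, so
$$r/K\le\delta(x,r)\le Kr^{1/s}.\tag{2}$$

### Step 3. The small scales

Take a Whitney decomposition of $\mathbb R^N-\Lambda$ into dyadic cubes that are very small relative to their distance from $\Lambda$. For cubes near $\Lambda$, normalize the maps $F_1^{-1}|4Q$ by homotheties in $\mathbb R^N$ and by $M$-adic dilations and translations in $cH\times\mathbb R$. By (A), the normalized maps are precompact.

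By (D), they can be approximated as closely as we wish by locally bi-Lipschitz embeddings $g_Q$ drawn from a finite list. The transition maps then also form a finite list. Near $\infty$, use $F_1^{-1}$ itself. On the finitely many remaining cubes, use any close locally bi-Lipschitz approximations.

The Gluing Lemma gives a homeomorphism close to $F_1^{-1}$ off $\Lambda$. It is onto, by degree. Call its inverse $F$. We may assume that $F_1^{-1}F$ moves each $x$ by less than $d(x)/10$. So $F$ extends over the circle and satisfies (B) and (2).

By finiteness, $F$ is uniformly bi-Lipschitz up to scale on the balls $B(x,d(x)/2)$. Thus (B) holds for $r\le d(x)$ as well, with
$$\delta(x,r)=\delta(x,d(x))\,r/d(x),$$
and (2) persists. Away from the circle, $F$ is bi-Lipschitz.

Estimate (2) is the two-sided bound of the Theorem. Property (B) at all scales shows that $d(x,y)\le d(x,z)$ implies $|Fx-Fy|\le K|Fx-Fz|$. For connected doubling spaces this implies quasisymmetry [H, Theorem 10.19]. This proves the existence statement. ∎

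## Part IV. The exponent $1/n$ cannot be reached

A $1/n$-Hölder image of a circle has finite $n$-dimensional Hausdorff measure. So the last statement of the Theorem is a consequence of the following.

**Proposition.** *If $G\ne1$ and $F:\Sigma^2H\to S^N$ is quasisymmetric, then the image $\Lambda$ of the suspension circle has $\mathcal H^n(\Lambda)=\infty$.*

*Proof.* Suppose not, and place $\Lambda$ in $\mathbb R^N$. Let $y\in\Lambda$ and let $r$ be small. By quasisymmetry, $B(y,r/2)$ contains a loop at distance at least $r/K$ from $\Lambda$ which is essential in the complement. It can be taken polygonal, with at most $K$ sides.

Cone the loop to $y$. Every sufficiently small rigid motion of the resulting disc meets $\Lambda$. Integrate over translations. For every small rotation, the projection of $\Lambda\cap B(y,r)$ along one of the rotated triangles then has $n$-measure at least $r^n/K$. In particular,
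$$\mathcal H^n(\Lambda\cap B(y,r))\ge r^n/K.\tag{3}$$
Also, $\Lambda$ has projections of positive measure onto a set of $n$-planes of positive measure.

By the Besicovitch–Federer theorem [M], $\Lambda$ is not purely unrectifiable. So it has an approximate tangent $n$-plane $\Pi$ at some point $y$. By (3), $\Lambda\cap B(y,r)$ lies within $o(r)$ of $\Pi$.

Blow up at this point. A subsequence of the normalized maps converges to a quasisymmetric homeomorphism from the infinite cone $cH\times\mathbb R$ onto $\mathbb R^N$, carrying the singular line into $\Pi$. Loops in the complement of the image line can be pushed off $\Pi$. Its fundamental group is therefore a quotient of $\pi_1(\mathbb R^N-\Pi)=\mathbb Z$. But that group is $G$, which is perfect and nontrivial. This is a contradiction. ∎
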